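\documentclass[10pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\sS}{\mathsf S}
\newcommand{\sM}{\mathsf M}
\newcommand{\tM}{\widetilde{\mathsf M}}
\newcommand{\sr}{\mathsf r}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
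\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A Parisi formula for networks with random weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a large square matrix with i.i.d.\ entries, and let $X$ be a matrix with a fixed number of columns. We determine the limit free energy of every model whose Hamiltonian is a Lipschitz function of the joint empirical measure of the rows of $X$ and of $AX$. This class contains perceptrons, multi-index models, and deep or recurrent networks with random weights. No convexity or symmetry is assumed. The limit is described by a Parisi-type formula over matrix-valued paths. As a consequence, matrices with i.i.d.\ entries converge almost surely in the sense of action convergence, which answers a question of Backhausz and Szegedy. The proof uses that the cascade transform of an arbitrary vector spin is concave in the path once the law of the spin is prescribed. We derive this from a Bochner identity.
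\end{abstract}

\maketitle

\section{Introduction}

\subsection{Models built on a random matrix}

Let $k\ge1$ be an integer, and let $A$ be an $N\times N$ matrix such that the entries of $\sqrt NA$ are i.i.d., with a fixed centered sub-Gaussian law of variance one. Each site $i\le N$ has a species $b_i$ in a finite set $\mathcal B$, and the proportion of sites of species $b$ converges to some $n_b>0$. For each $b$, we fix a probability measure $\mu_b$ on $[-1,1]^k$. A configuration is a matrix $X\in\R^{N\times k}$ with rows $x_1,\dots,x_N$. We associate with it the empirical measure
\[
L_N(X):=\frac1N\sum_{i=1}^N\delta_{(b_i,\,x_i,\,(AX)_i)}\in\mathcal P(\mathcal B\times\R^k\times\R^k).
\]
We equip this space of probability measures with the bounded Lipschitz distance $d$. For a Lipschitz function $\Phi$ on it, we consider the free energy
\begin{equation}\label{e.def.F}
F_N(\Phi):=\frac1N\log\int e^{N\Phi(L_N(X))}\prod_{i=1}^N\d\mu_{b_i}(x_i).
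\end{equation}

\begin{theorem}[Limit free energy]\label{t.general}
For every Lipschitz function $\Phi$, the free energy $F_N(\Phi)$ converges almost surely to a constant $\cF(\Phi)$ that does not depend on the law of the entries of $A$. Moreover, with $\cF_\tau(\Phi)$ given by the variational formula~\eqref{e.def.Ftau} below, we have
\begin{equation}\label{e.general}
|\cF(\Phi)-\cF_\tau(\Phi)|\le C\sqrt\tau
\end{equation}
whenever $1/\tau$ is a large integer. The constant $C$ depends only on $k$ and on the Lipschitz constant of $\Phi$.
\end{theorem}

At zero temperature, this identifies all the joint laws of $(X,AX)$ that can be realized.

\begin{corollary}[Convergence of profiles]\label{c.profile}
Almost surely, the set $\{L_N(X):x_i\in\supp\mu_{b_i}\text{ for all }i\}$ converges in Hausdorff distance to the deterministic compact set
\[
\Big\{\nu:\lim_{\beta\to\infty}\beta^{-1}\cF\big(-\beta\,d(\cdot,\nu)\big)=0\Big\}.
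\]
\end{corollary}

With one species and $\mu_b$ uniform on $[-1,1]^k$, the set in Corollary~\ref{c.profile} is the $k$-profile of $A$. Convergence of the $k$-profiles for every $k$ is the definition of \emph{action convergence}, the limit theory of Backhausz and Szegedy~\cite{BS} that extends both dense and sparse graph limits. For matrices with independent entries $\pm N^{-1/2}$, they obtained almost sure action convergence along subsequences, and left open the convergence of the whole sequence. Corollary~\ref{c.profile} proves it.

A site may be forced to have zeros in some coordinates of $x_i$, so different blocks of $A$ can serve as independent rectangular matrices. Here are three families of models covered in this way.

\smallskip
\noindent\textbf{Multi-index models.}
Take one species for the weights and one for the data, with $x_j=0$ at data sites. Then $(AX)_j$ lists the $k$ pre-activations of the $j$-th data point. Some columns of $X$ can be frozen to act as a teacher. We obtain the free energy and the minimal empirical risk for every bounded Lipschitz loss. In particular, this covers two-layer networks with a fixed number of hidden units.

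\smallskip
\noindent\textbf{Deep networks.}
Take one species per layer, and let layer $\ell$ store its activity in column $\ell$ of $X$. Its pre-activation is then column $\ell-1$ of $AX$, and the relation between the two is a condition on $L_N(X)$. For bounded Lipschitz activations, an approximate solution of these relations can be corrected one layer at a time. Hence the maximum over all inputs of a Lipschitz function of the empirical measure of the output converges, at every depth.

\smallskip
\noindent\textbf{Recurrent networks.}
With one species, we can penalize the distance between $x_i$ and $\varphi((AX)_i)$. Theorem~\ref{t.general} then gives the quenched entropy of the approximate equilibria of the network $x\mapsto\varphi(Ax)$.

\smallskip
The Hamiltonian in~\eqref{e.def.F} may not involve $A^{\mathsf T}$, and we do not treat symmetric matrices. We also do not address constraints that must hold at every single site.

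\subsection{The variational formula}

We deduce Theorem~\ref{t.general} from an exact formula for the following model. Let $\Sigma=\bigsqcup_b\Sigma_b$ be a finite set of spin values. Each $\sigma\in\Sigma$ carries two vectors $x=x(\sigma)$ and $y=y(\sigma)$ in $\R^k$. A configuration $\boldsymbol\sigma=(\sigma_i)_{i\le N}$ with $\sigma_i\in\Sigma_{b_i}$ has an empirical measure $\rho_N\in\mathcal P(\Sigma)$, and defines matrices $X,Y\in\R^{N\times k}$ with rows $x(\sigma_i)$ and $y(\sigma_i)$. Let $G$ have independent $\mathrm N(0,1/N)$ entries, and fix $\tau>0$. If $\nu_N$ is a possible value of $\rho_N$, we set
\[
Z_N(\nu_N):=\sum_{\boldsymbol\sigma:\,\rho_N=\nu_N}\exp\Big(-\frac1{2\tau}|GX-Y|^2\Big).
\]
Here $|\cdot|$ is the Frobenius norm, and we write $a\cdot a'$ for the associated scalar product.

Let $\cQ$ be the set of paths $p$ from $[0,1)$ to the positive semidefinite $k\times k$ matrices that are increasing for the order $\preceq$, and constant on the intervals of some dyadic partition. That is, for some $L$ such that $L+1$ is a power of two, $p$ takes a value $p_\ell$ on each interval $[m_\ell,m_{\ell+1})$, where $m_\ell=\ell/(L+1)$. We set $p_{-1}:=0$, $p(1):=p_L$, and $\la h,p\ra_{L^2}:=\int_0^1h\cdot p$.

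Let $z_0,\dots,z_L$ be independent standard Gaussian vectors. For a function $V_L$ of these vectors, we define
\begin{equation}\label{e.recursion}
V_{\ell-1}:=\frac1{m_\ell}\log\E_{z_\ell}e^{m_\ell V_\ell}\quad(1\le\ell\le L),\qquad\cN[V_L]:=\E V_0.
\end{equation}
A \emph{cascade field} with path $p$ is a sum $\sum_\ell(p_\ell-p_{\ell-1})^{1/2}z_\ell$. Let $v$ and $w$ be cascade fields with paths $h$ and $p$, built from disjoint coordinates of the $z_\ell$. Let $c\succeq p(1)$, and let $z$ be another standard Gaussian vector in $\R^k$. For $\phi:\Sigma\to\R$, we set
\[
\psi_b(c,p,h,\phi):=\cN\Big[\log\sum_{\sigma\in\Sigma_b}\E_z\exp\Big(\phi(\sigma)+x\cdot v-\frac12x\cdot h(1)x-\frac{|w+(c-p(1))^{1/2}z-y|^2}{2\tau}\Big)\Big].
\]
Refining the partition does not change this quantity. Given $\nu\in\mathcal P(\Sigma)$, we discard the points of $\Sigma$ with zero mass, write $c_\nu:=\int xx^{\mathsf T}\d\nu$, and define
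\begin{align}
\Psi_\nu(c,p,h)&:=\inf_{\phi:\Sigma\to\R}\Big\{\sum_b\nu(\Sigma_b)\,\psi_b(c,p,h,\phi)-\int\phi\,\d\nu\Big\},\notag\\
\sS_\tau(\nu)&:=\inf_{p\in\cQ,\ p(1)\preceq c_\nu}\ \sup_{h\in\cQ}\Big\{\Psi_\nu(c_\nu,p,h)+\frac12\la h,p\ra_{L^2}\Big\}.\label{e.def.S}
\end{align}

\begin{theorem}[Parisi formula]\label{t.main}
If $\nu_N$ converges to $\nu$, then $N^{-1}\log Z_N(\nu_N)$ converges to $\sS_\tau(\nu)$ in $L^1$.
\end{theorem}

We can now define the quantity in~\eqref{e.general}. Let $\mu_{b,\tau}$ be the image of $\mu_b$ under rounding to $\tau\Z^k$. Let $\Sigma_b$ be the set of triples $(b,x,y)$ with $\mu_{b,\tau}(x)>0$ and $y\in\tau\Z^k\cap[-1/\tau,1/\tau]^k$. Then
\begin{equation}\label{e.def.Ftau}
\cF_\tau(\Phi):=\frac k2\log\frac\tau{2\pi}+\sup_{\nu\in\mathcal P(\Sigma):\ \nu(\Sigma_b)=n_b\ \forall b}\Big\{\Phi(\nu)+\int\log\mu_{b,\tau}(x)\,\d\nu+\sS_\tau(\nu)\Big\}.
\end{equation}

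The analytic input for Theorem~\ref{t.main} is the following statement about a single spin.

\begin{theorem}[Concavity]\label{t.concave}
Let $\Sigma$ be a finite set, let $a:\Sigma\to\R^D$, let $\nu\in\mathcal P(\Sigma)$ have full support, and let $0<m_1<\dots<m_L<1$ be arbitrary exponents in~\eqref{e.recursion}. The mapping
\[
(C_0,\dots,C_L)\mapsto\inf_{\phi:\Sigma\to\R}\Big\{\cN\Big[\log\sum_{\sigma\in\Sigma}\exp\Big(\phi(\sigma)+a(\sigma)\cdot\sum_{\ell=0}^LC_\ell^{1/2}z_\ell\Big)\Big]-\int\phi\,\d\nu\Big\}
\]
is concave on the set of $(L+1)$-tuples of positive semidefinite $D\times D$ matrices.
\end{theorem}

\subsection{Perceptrons and non-convex spin glasses}

The study of the free energy of perceptrons goes back to Gardner~\cite{Gardner}. For one layer with scalar pre-activations and Ising or spherical weights, formulas valid at all temperatures were recently proved in~\cite{OAising,OAsph,FuSohn}; see~\cite{CM} for further references, and~\cite{CCGM} for related variational bounds. For several pre-activations, outer bounds on the set of achievable laws were obtained in~\cite{MZ}. We are not aware of an earlier formula for general multi-index models, or for networks in which one random matrix acts on the output of another.

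Our starting point is the work of Chen and Mourrat~\cite{CM}. They explain the one-layer formulas through a Hamilton--Jacobi equation with a bilinear nonlinearity, whose initial condition is the sum of a convex function of one path and an arbitrary function of a second path. Up to the sign convention, \eqref{e.def.S} has the shape of their formula. Two of their structural hypotheses fail for the models above. The initial condition is not a sum, since the same site receives a pre-activation and emits a spin. The spins are also arbitrary, whereas the required convexity was known for Ising spins~\cite{CIM}, for Ising spins with fixed magnetization~\cite{BM}, and for spherical spins~\cite{CMsph}. Theorem~\ref{t.concave} supplies it for all spins with finitely many values.

For non-convex models whose Hamiltonian is a Gaussian process, Ho~\cite{Ho} proved convergence of the free energy, and Chen, Ho and Issa~\cite{CHI} identified the limit. We borrow from these works and from~\cite{BM} the idea of prescribing the empirical measure of the spins. The proofs in~\cite{Ho,CHI} use an observation of Aronow and Lopatto: given the spins, the disorder has a log-concave law. That argument relies on the Hamiltonian being linear in the disorder, which is not the case here.

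\subsection{Outline of the proof and organization of the paper}

In Section~\ref{s.concave}, we reduce Theorem~\ref{t.concave} to a Poincar\'e inequality, which we prove by the $L^2$ method familiar from proofs of the Brascamp--Lieb inequality. A related Bochner identity underlies the stability of flat partitions of Gaussian space in~\cite{MX}.

Section~\ref{s.enriched} introduces the enriched model and shows that its overlaps concentrate given the overlap of the cascade. We only use the simplest Ghirlanda--Guerra identities~\cite{GG}. The device of comparing two neighboring levels of a fine cascade is taken from~\cite{OAmp}.

In Section~\ref{s.main}, we prove Theorem~\ref{t.main}. The upper bound uses the contact-point argument of~\cite{Mourrat}, on a shrinking domain as in~\cite{CM}. For the lower bound, a cavity computation in the spirit of~\cite{ASS,CMvec} produces an approximate critical point $(p,h,\phi)$. By Theorem~\ref{t.concave}, the path $h$ then nearly achieves the supremum in~\eqref{e.def.S}. Section~\ref{s.general} contains the proofs of Theorem~\ref{t.general} and Corollary~\ref{c.profile}.

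\section{Concavity of cascade transforms}\label{s.concave}

\subsection{Tilted measures}\label{s.tilt}

Let $0=m_0<m_1<\dots<m_{L+1}=1$ and $\kappa_\ell:=m_{\ell+1}-m_\ell$. Consider a Hamiltonian $H(z_0,\dots,z_L,\sigma)$, where $\sigma$ is a state with some reference measure, and where $z_0$ may include any quenched randomness. We set $V_{L+1}:=H$ and $V_L:=\log\int e^H\d\sigma$, and define $V_\ell$ by~\eqref{e.recursion}. The \emph{tilted measure} $\Q$ is the probability measure on $(z_0,\dots,z_L,\sigma)$ with density
\[
\exp\Big(\sum_{\ell=1}^{L+1}m_\ell(V_\ell-V_{\ell-1})\Big)=\exp\Big(H-\sum_{\ell=0}^L\kappa_\ell V_\ell\Big)
\]
with respect to the reference measure. Expectations of functions of the state are taken under $\Q$. We write $\E_\ell$ for the conditional expectation given $z_0,\dots,z_\ell$, with $\E_{L+1}$ the identity, and we set $\Delta_\ell:=\E_\ell-\E_{\ell-1}$. The following facts are checked by backward induction.

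\begin{enumerate}
\item[(i)] If a term is added to $H$, the increments of the $V_\ell$ obey the same recursion, with $\E_{\ell-1}$ in place of the reference integration at level $\ell$.
\item[(ii)] If $H$ is a sum of functions of disjoint groups of variables, then each $V_\ell$ is additive and $\Q$ is a product measure.
\item[(iii)] If $\partial$ is the derivative in a parameter of $H$, or in a coordinate of $z_0,\dots,z_\ell$, then
\[
\partial V_\ell=\E_\ell\partial H,\qquad\partial\E_\ell f=\E_\ell\partial f+\cV_\ell(f,\partial H),\qquad\text{where}\quad\cV_\ell(f,g):=\sum_{j>\ell}m_j\E_\ell[\Delta_jf\,\Delta_jg].
\]
\end{enumerate}

\subsection{A Poincar\'e inequality}

In this subsection, the variable $z_0$ is absent, the state space $\Sigma$ is finite, and $H$ is affine in $z=(z_1,\dots,z_L)$. The functions $V_\ell$ are then smooth, and their derivatives of positive order are bounded. Gradients are taken in $z$.

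For a vector field $v=(v_1,\dots,v_L)$ depending on $(z,\sigma)$, we set
\[
P_jv:=(\E_jv_1,\dots,\E_jv_j,0,\dots,0)\quad(0\le j\le L),\qquad P_{L+1}v:=v.
\]
These are nested orthogonal projections, and $P_0=0$. We define
\[
\sM:=\sum_{j=1}^{L+1}m_j\Delta_j=I-\sum_{i=0}^L\kappa_i\E_i,\qquad\tM:=\sum_{j=1}^{L+1}m_j(P_j-P_{j-1})=I-\sum_{i=0}^L\kappa_iP_i,
\]
as well as the quadratic forms $\cV(u):=\E[u\,\sM u]=\cV_0(u,u)$ and $\cE(u):=\E[\nabla u\cdot\tM\nabla u]$. They are comparable to $\Var u$ and to $\E|\nabla u|^2$ respectively.

\begin{proposition}\label{p.poincare}
For every $u\in H^1(\Q)$, we have $\displaystyle\min_{g:\Sigma\to\R}\cV(u-g(\sigma))\le\cE(u)$.
\end{proposition}

\begin{proof}
For $1\le j\le L$, the law of $(z_1,\dots,z_j)$ has density proportional to $e^{-\Theta_j}$, where
\[
\Theta_j:=\frac12\sum_{\ell\le j\wedge L}|z_\ell|^2-m_jV_j+\sum_{i<j}\kappa_iV_i.
\]
The same formula with $j=L+1$ describes the law of $(z,\sigma)$. Let $\delta_jv:=\nabla\Theta_j\cdot v-\operatorname{div}v$ and $\delta:=\delta_{L+1}$. Testing against functions of $z_1,\dots,z_j$ shows that
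\begin{equation}\label{e.commute}
\E_j\delta v=\delta_jP_jv.
\end{equation}
On the space of centered functions, we consider the operator $\cL u:=\sM^{-1}\delta\tM\nabla u$. It is the generator of the form $\cE$ for the scalar product $\cV_0$.

\smallskip
\noindent\emph{Step 1: The Bochner inequality.}
We show that, if $u$ is smooth and compactly supported, then
\begin{equation}\label{e.bochner}
\cV(\cL u)\ge\cE(u).
\end{equation}
Let $v:=\tM\nabla u$ and $b^j:=P_j\nabla u$, so that $v^j:=P_jv=\sum_{i<j}\kappa_i(b^j-b^i)$. These fields are smooth and bounded, with bounded derivatives. Let $c_j:=1/m_j-1/m_{j+1}$ for $1\le j\le L$, and $c_{L+1}:=1$. Then $\sM^{-1}=\sum_jc_j\E_j$ on centered functions, and $\tM^{-1}=\sum_jc_jP_j$. By~\eqref{e.commute} and two integrations by parts,
\begin{equation}\label{e.expand}
\cV(\cL u)=\sum_{j=1}^{L+1}c_j\E(\delta_jv^j)^2=\sum_{j=1}^{L+1}c_j\E\big[\tr\big((Dv^j)^2\big)+v^j\cdot D^2\Theta_j\,v^j\big].
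\end{equation}

Let $\nabla^i$ denote the gradient in $z_1,\dots,z_i$. Extending matrices by zeros, we set
\[
K_i:=\cV_i(\nabla^iH,\nabla^iH),\qquad B_i:=\cV_i(\nabla^iu,\nabla^iH),\qquad J_i:=\cV_i(\nabla^iu,\nabla^iu).
\]
These matrices vanish for $i=0$ and $i=L+1$. Since $H$ is affine, fact (iii) gives $D^2V_i=K_i$ and $Db^i=\E_i[(\nabla^i)^2u]+B_i$. In particular, $D^2\Theta_j=I-m_jK_j+\sum_{i<j}\kappa_iK_i$. We now compute the three contributions to~\eqref{e.expand}.

The identity matrix contributes $\sum_jc_j\E|v^j|^2=\E[v\cdot\tM^{-1}v]=\cE(u)$.

Since $c_im_i=\kappa_i\sum_{j>i}c_j$, the terms containing $K_i$ add up to
\[
\kappa_i\sum_{j>i}c_j\E\big[v^j\cdot K_iv^j-v^i\cdot K_iv^i\big].
\]
The first $i$ blocks of $v^j$ form a martingale in $j\ge i$, with increments $m_j\Delta_j\nabla^iu$. Using that $\sum_{j'\ge j}c_{j'}=1/m_j$, we find that the last display equals $\kappa_i\E\tr(K_iJ_i)$.

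For the trace terms, we use that for every quadratic form $Q$ and all $y_0,\dots,y_{L+1}$,
\[
\sum_{j=1}^{L+1}c_j\,Q\Big(\sum_{i<j}\kappa_i(y_j-y_i)\Big)=\sum_{i=0}^L\kappa_i\,Q(y_{L+1}-y_i).
\]
Indeed, adding the points one at a time shows that the terms $j\le L$ sum to the variance of $y_0,\dots,y_L$ for the weights $\kappa_i$. The last term is $Q$ evaluated at the difference between $y_{L+1}$ and their mean. We apply this with $y_j=Db^j$ and $Q(y)=\tr(y^2)$. The matrix $D^2u-\E_i[(\nabla^i)^2u]$ is symmetric, and it is orthogonal to $B_i$ in expectation. Hence
\[
\E\tr\big((D^2u-Db^i)^2\big)\ge\E\tr(B_i^2).
\]

Altogether, $\cV(\cL u)\ge\cE(u)+\sum_i\kappa_i\E[\tr(B_i^2)+\tr(K_iJ_i)]$. The block matrix formed by $K_i$, $B_i$ and $J_i$ is positive semidefinite. We can thus write $K_i=\sum_r\xi_r\xi_r^{\mathsf T}$, $J_i=\sum_r\eta_r\eta_r^{\mathsf T}$ and $B_i=\sum_r\eta_r\xi_r^{\mathsf T}$, and then
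\[
\tr(B_i^2)+\tr(K_iJ_i)=\frac12\sum_{r,r'}(\xi_r\cdot\eta_{r'}+\xi_{r'}\cdot\eta_r)^2\ge0.
\]
This proves~\eqref{e.bochner}.

\smallskip
\noindent\emph{Step 2: The spectral gap.}
The operator $\cL_0:=\delta\nabla$ is a finite direct sum of weighted Laplacians on Euclidean space. It is therefore essentially self-adjoint on $C_c^\infty$; see~\cite[Section~3.2]{BGL}. The field $\nabla(\Theta_{L+1}-\Theta_j)$ is bounded in the first $j$ blocks, so $(\delta-\delta_j)P_j$ is a bounded operator. By~\eqref{e.commute}, so is $\delta\tM-\sM\delta$. Hence $\cL=\cL_0+\mathsf B\nabla$ for a bounded operator $\mathsf B$.

Since $\nabla(\lambda+\cL_0)^{-1}$ has norm at most $\lambda^{-1/2}$, the operator $\lambda+\cL$ maps the centered functions in the domain of $\cL_0$ onto all centered functions when $\lambda$ is large. Being symmetric and nonnegative for $\cV_0$, the operator $\cL$ is thus self-adjoint, with the same domain and core as $\cL_0$. The inequality~\eqref{e.bochner} extends to this domain, and reads $\cV(\cL u)\ge\cV_0(\cL u,u)$. The spectrum of $\cL$ therefore avoids the interval $(0,1)$. Its kernel consists of the functions of $\sigma$ alone, and the result follows.
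\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.concave}]
Replacing $\E V_0$ by $m^{-1}\log\E e^{mV_0}$ changes $\cN$ by $O(m)$, uniformly in $\phi$, since $V_0$ is Lipschitz in $z_0$. After relabeling the levels, it thus suffices to treat the case in which $z_0$ is absent. By continuity, we may assume that all the $C_\ell$ are positive definite.

A line through $(C_\ell)$ has the form $C_\ell^{1/2}(I+tA_\ell)C_\ell^{1/2}$, with $A_\ell$ symmetric. Along it, we may use the Hamiltonian
\[
H_t:=\phi(\sigma)+\sum_\ell C_\ell^{1/2}a(\sigma)\cdot(I+tA_\ell)^{1/2}z_\ell.
\]
Let $f(t)$ be the corresponding infimum. As a function of $\phi$ modulo constants, the expression being minimized is coercive, and its Hessian $g\mapsto\cV(g)$ is positive definite. Hence $f$ is smooth. Taking for $\phi$ the minimizer at $t=0$, fact (iii) gives
\[
f''(0)=\E[\ddot H_0]+\min_{g}\cV(\dot H_0+g).
\]
Let $\mathsf A$ be the block-diagonal matrix with blocks $A_\ell$, and let $u:=z\cdot\mathsf A\nabla H_0$. Then $\dot H_0=u/2$ and $\ddot H_0=-z\cdot\mathsf A^2\nabla H_0/4$. The vector $\nabla H_0$ depends only on $\sigma$, and $\nabla\Theta_{L+1}=z-\tM\nabla H_0$. Since $\mathsf A$ commutes with $\tM$, an integration by parts yields
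\[
\E[z\cdot\mathsf A^2\nabla H_0]=\E[\mathsf A\nabla H_0\cdot\tM\mathsf A\nabla H_0]=\cE(u).
\]
Thus $4f''(0)=\min_g\cV(u-g)-\cE(u)\le0$, by Proposition~\ref{p.poincare}.
\end{proof}

\begin{corollary}\label{c.concave}
For fixed $\nu$, $c$ and $p$, the mapping $h\mapsto\Psi_\nu(c,p,h)$ is concave on $\cQ$.
\end{corollary}

\begin{proof}
The infimum over $\phi$ splits over the species, so we consider a single one. Let $D:=\tau I+c-p(1)$. Integrating over $z$ in the definition of $\psi_b$ replaces the last term of the exponent by
\[
-\tfrac12w\cdot D^{-1}w+y\cdot D^{-1}w-\tfrac12y\cdot D^{-1}y+\text{constant}.
\]
The first term does not depend on $\sigma$. By fact (i), we may remove it if we use the transition kernels of the associated tilted measure. Under these kernels, each partial sum of $w$ is a linear function of the previous one plus an independent centered Gaussian vector. Hence $D^{-1}w$ is again a cascade field, with a path that does not depend on $h$.

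The terms $-\frac12x\cdot h(1)x$ and $-\frac12y\cdot D^{-1}y$ can be absorbed into $\phi$, which changes the infimum by an affine function of $h$. What remains is the mapping of Theorem~\ref{t.concave} for $a=(x,y)$, evaluated at block-diagonal matrices that are affine in $h$.
\end{proof}

\section{The enriched model}\label{s.enriched}

From now on, $m_\ell=\ell/(L+1)$ and $\kappa:=1/(L+1)$. Constants $C$ may depend on $\Sigma$, $k$ and $\tau$. Constants $C_L$ may also depend on $L$, and on the parameter $\Lambda$ introduced below.

\subsection{Definition and a priori estimates}

We first record that $Z_N$ is continuous in its argument.

\begin{lemma}\label{l.cont}
Let $\nu_N$ and $\nu_N'$ be empirical measures of $N$ spins, and arrange the species so that they agree at as many sites as possible. Then
\[
|\log Z_N(\nu_N)-\log Z_N(\nu_N')|\le C(1+\|G\|_{\mathrm{op}})^2N|\nu_N-\nu_N'|^{1/2}.
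\]
\end{lemma}

\begin{proof}
Let $\delta:=|\nu_N-\nu_N'|$. Changing at most $C\delta N$ spins turns a configuration of one type into a configuration of the other. This changes the energy by at most $C(1+\|G\|_{\mathrm{op}})^2N\sqrt\delta$. Each image has at most $e^{CN\sqrt\delta}$ preimages.
\end{proof}

The enriched Hamiltonians have the form
\begin{equation}\label{e.enriched}
H:=H_\circ(\boldsymbol\sigma)+v\cdot X-\frac1{2\tau}|Z-Y|^2,\qquad Z:=\sqrt\theta\,gX+w+z.
\end{equation}
Here $g$ is a standard Gaussian $N\times N$ matrix, which is part of the quenched randomness. The matrices $v,w\in\R^{N\times k}$ are independent, and their rows are i.i.d.\ cascade fields. The matrix $z$ has i.i.d.\ centered Gaussian rows and is part of the state. The number $\theta N$ and the variances of all entries are bounded by $C$. We write
\[
U:=(Y-Z)/\tau,\qquad\bar F:=\E V_0/N.
\]
We use two choices of $H_\circ$.
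\begin{enumerate}
\item[(I)] The species are deterministic, and $H_\circ$ is constant on $\{\rho_N=\nu_N\}$ and equal to $-\infty$ elsewhere.
\item[(II)] The species are i.i.d.\ and quenched, and $H_\circ=-\Lambda N|\rho_N-\nu|^2+N\sum_\sigma\lambda_\sigma\rho_N(\sigma)$.
\end{enumerate}

The fields may include a \emph{perturbation}. For $1\le\ell\le L$, $a\in\{e_r+e_{r'}:1\le r\le r'\le k\}$ and $\xi\in\{X,U\}$, let $\zeta^\xi_{\ell,a}\in\R^N$ be a standard Gaussian vector of level $\ell$. We add $\lambda^X_{\ell,a}\zeta^X_{\ell,a}a^{\mathsf T}$ to $v$, and $\lambda^U_{\ell,a}\zeta^U_{\ell,a}a^{\mathsf T}$ to $w$. All the parameters $\lambda$, including the $\lambda_\sigma$, lie in $[1/L,3/L]$.

We use the standard representation by Ruelle cascades; see~\cite[Chapter~14]{Talagrand} and~\cite{PT}. Let $(\mathsf v_\alpha)$ be the cascade weights with parameters $m_1,\dots,m_L$, and attach independent copies of $z_\ell$ to the vertices of depth $\ell$. Then
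\[
\E V_0=\E\log\sum_\alpha\mathsf v_\alpha\int e^H.
\]
Let $\la\cdot\ra$ be the associated Gibbs measure. Under $\E\la\cdot\ra$, one replica has law $\Q$. For two replicas, the depth $\alpha^1\wedge\alpha^2$ of the last common ancestor is uniform on $\{0,\dots,L\}$. Given that it equals $i$, the two replicas have the law $\Q^i$ of two samples from $\Q$ that share $z_0,\dots,z_i$ and are conditionally independent afterwards.

For $\xi\in\{X,U\}$, we set $R^\xi_{ll'}:=(\xi^l)^{\mathsf T}\xi^{l'}/N$ for replicas $l$ and $l'$. We denote by $\sr^\xi$ the path with values
\[
\sr_i^\xi:=\E[(\E_i\xi)^{\mathsf T}(\E_i\xi)]/N=\E\la R^\xi_{12}\mid\alpha^1\wedge\alpha^2=i\ra.
\]
By the martingale property, $\sr^\xi\in\cQ$ and $\sr^\xi(1)\preceq\E\la R^\xi_{11}\ra$.

Let $C^v_{12}$ and $C^Z_{12}$ be the covariance matrices between a row of $v$, respectively of $Z$, at two replicas. If they vary with a parameter, Gaussian integration by parts gives
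\begin{equation}\label{e.ibp}
\partial\bar F=\frac12\E\big\la R^X_{11}\cdot\partial C^v_{11}-R^X_{12}\cdot\partial C^v_{12}+(R^U_{11}-\tau^{-1}I)\cdot\partial C^Z_{11}-R^U_{12}\cdot\partial C^Z_{12}\big\ra.
\end{equation}
The covariance of $z$ contributes to $C^Z_{11}$ only.

\begin{lemma}\label{l.moments}
There is a constant $K$, which depends neither on $H_\circ$ nor on $v$, such that $\E\la|U|^2\ra\le KN$. For each $t>0$, the quantity $\E\la e^{t|U|^2/N}\ra$ is bounded for $N$ large. All the moments of $|\zeta^\xi_{\ell,a}|/\sqrt N$ under $\Q$ are bounded for $N$ large. Finally, $\E|V_0-\E V_0|\le C_LN^{3/4}$.
\end{lemma}

\begin{proof}
Let $\la\cdot\ra_\circ$ be the Gibbs measure without the last term of $H$. For $0\le t\le\tau/2$, Jensen's inequality gives
\[
\la e^{t|U|^2}\ra\le\la e^{\tau|U|^2/2}\ra^{2t/\tau}=\la e^{-\tau|U|^2/2}\ra_\circ^{-2t/\tau}\le e^{t\la|U|^2\ra_\circ}\le\la e^{t|U|^2}\ra_\circ.
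\]
In particular, $\la|U|^2\ra\le\la|U|^2\ra_\circ$. Under $\E\la\cdot\ra_\circ$ and given $\boldsymbol\sigma$, the rows of $Z$ are independent centered Gaussian vectors with bounded variance. The first two claims follow.

The gradient in $\zeta=\zeta^\xi_{\ell,a}$ of the logarithm of the density of $\Q$ has norm at most $S:=C(|\xi|+\kappa\sum_j|\E_j\xi|)$. Integrating by parts,
\[
\E|\zeta|^{2q}\le(N+2q)\E|\zeta|^{2q-2}+\E[|\zeta|^{2q-1}S],
\]
and the third claim follows from H\"older's inequality.

Given the species, the Gaussian Poincar\'e inequality bounds the variance of $V_0$ by $CN$. In case (II), the conditional mean of $V_0$ depends only on the numbers of sites of each species. Suppose that the species of $\delta N$ sites are changed. Resetting the spins at these sites is a map with at most $|\Sigma|^{\delta N}$ preimages per point. By the moment bounds above, it changes $H$ by at most $C_LN\sqrt\delta$ on average under $\E\la\cdot\ra$. By Jensen's inequality, the conditional mean of $V_0$ changes by at most $C_LN\sqrt\delta$. Since the proportions fluctuate by $O(N^{-1/2})$, the last claim follows.
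\end{proof}

By~\eqref{e.ibp} and Lemma~\ref{l.moments}, the perturbation changes $\bar F$ by at most $C/L$. The functions $\psi_b$ correspond to $N=1$ and $\theta=0$. The same two facts thus show that, uniformly in $\nu$ and $h$, and for bounded $c,c'$,
\begin{equation}\label{e.lip}
|\Psi_\nu(c,p,h)-\Psi_\nu(c',p',h)|\le C\big(|c-c'|+|p-p'|_{L^1}\big).
\end{equation}

\subsection{Concentration of the overlaps}

Let $\lambda$ be one of the parameters, and let $O:=\partial_\lambda H/N$. This is $\zeta^\xi_{\ell,a}\cdot\xi a/N$ if $\lambda=\lambda^\xi_{\ell,a}$, and $\rho_N(\sigma)$ if $\lambda=\lambda_\sigma$.

\begin{lemma}\label{l.fluct}
With $\eta:=N^{-1/8}$, we have for $N$ large
\[
\E|O-\E O|\le\frac2\eta\big(\bar F(\lambda+\eta)+\bar F(\lambda-\eta)-2\bar F(\lambda)\big)+C_L\eta.
\]
\end{lemma}

\begin{proof}
Let $D_\pm:=\pm(V_0(\lambda\pm\eta)-V_0(\lambda))/(\eta N)$. All the exponents $m_1,\dots,m_{L+1}$ are at least $\kappa$. By fact (i) and Jensen's inequality,
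\[
\E_0\exp\big(\kappa(H(\lambda\pm\eta)-H(\lambda))\big)\le\exp(\pm\kappa\eta ND_\pm).
\]
Moreover, $H(\lambda\pm\eta)-H(\lambda)\ge\pm\eta NO-C\eta^2|\zeta|^2$, where the last term is only present if $\lambda=\lambda^U_{\ell,a}$. Hence $\E(O-D_+)_+$ and $\E(D_--O)_+$ are at most $C_L\eta$. By Lemma~\ref{l.moments}, we also have $\E|D_\pm-\E D_\pm|\le C_L\eta$. It follows that
\[
\E|O-\E O|=2\E(O-\E O)_+\le2(\E D_+-\E D_-)+C_L\eta.\qedhere
\]
\end{proof}

We measure the fluctuations of the overlaps by
\[
\cD^\xi:=\E\big\la|R^\xi_{11}-\E\la R^\xi_{11}\ra|+|R^\xi_{12}-\sr^\xi_{\alpha^1\wedge\alpha^2}|\big\ra.
\]

\begin{proposition}\label{p.overlap}
Fix $L$ and $\xi\in\{X,U\}$. Consider a sequence of enriched models with $N\to\infty$, along which $\E|O-\E O|$ tends to zero for each of the parameters $\lambda^\xi_{\ell,a}$. Then $\limsup\cD^\xi\le CL^{-1/4}$.
\end{proposition}

\begin{proof}
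We fix $a$ and write $\chi:=\xi a\in\R^N$, $M_j:=\E_j\chi$, $r:=\chi^1\cdot\chi^2/N$ and $q_j:=\chi\cdot M_j/N$.

\smallskip
\noindent\emph{Step 1: Two identities.}
Let $1\le i\le L-2$. We work under $\Q^i$, and set $f:=r-\E r$ and $s_i:=\E f^2$. The density of $\Q^i$ is
\[
\exp\Big(H^1+H^2-\kappa\sum_{j>i}(V_j^1+V_j^2)-(\kappa+m_{i+1})V_i-\kappa\sum_{j<i}V_j\Big),
\]
where sums over levels stop at $j=L$. The gradient of its logarithm in the vector $\zeta^\xi_{\ell,a}$ of the first replica is $\lambda^\xi_{\ell,a}S_\ell$, where
\[
S_\ell=\chi^1-\kappa\sum_{j\ge\ell}M^1_j\quad(\ell>i),\qquad S_i=S_{i+1}+\chi^2-\kappa\sum_{j>i}M_j^2-(\kappa+m_{i+1})M_i.
\]
Let $O$ be the observable associated with $\lambda^\xi_{\ell,a}$, evaluated at the first replica. Since $\E f=0$, the hypothesis and the moment bounds imply that $\E[fO]\to0$. We integrate by parts in $\zeta^\xi_{\ell,a}$. The divergence of $\chi^1$ is a constant, which does not contribute since $\E f=0$. The term containing the gradient of $f$ is $O(1/N)$. Hence $\E[f\,\chi^1\cdot S_\ell]/N\to0$ for $\ell\ge i$.

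We subtract the cases $\ell=i$ and $\ell=i+1$. For $j\ge i$, the variable $\chi^1\cdot M^2_j/N$ is a conditional expectation of $r$. Its covariance with $r$ is therefore at most $s_i$, and it equals $\Var q_i$ when $j=i$. Since $1-\kappa(L-i)=m_{i+1}$, we get $m_{i+1}s_i\le(\kappa+m_{i+1})\Var q_i+o(1)$, and so
\[
s_i\le2\Var q_i+o(1).
\]
Subtracting the cases $\ell=i+1$ and $\ell=i+2$ gives $\Cov(q_i,q_{i+1})=o(1)$. Therefore
\[
s_i\le2\E(q_{i+1}-q_i)^2+o(1)\le2N^{-2}\E\big[|\chi|^2|M_{i+1}-M_i|^2\big]+o(1).
\]
By the Cauchy--Schwarz inequality and Burkholder's inequality in $L^4$, we conclude that
\[
\sum_is_i\le CN^{-2}\E|\chi|^4+o(1)\le C+o(1).
\]

\smallskip
\noindent\emph{Step 2: Conclusion.}
Let $\Gamma_i^a$ be the conditional covariance matrix of $\xi a$ given $z_0,\dots,z_i$. Decomposing each $\chi^l$ as $M_i+(\chi^l-M_i)$ gives
\[
s_i\ge\Var(|M_i|^2/N)+\E|\Gamma^a_i|^2/N^2.
\]
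The matrices $aa^{\mathsf T}$ span the symmetric matrices. The first term thus controls the fluctuations of $(\E_i\xi)^{\mathsf T}(\E_i\xi)/N$. The second term controls the operator norm of the conditional covariance of each column of $\xi$. By the Cauchy--Schwarz inequality, under $\Q^i$,
\[
\E\big|R^\xi_{12}-(\E_i\xi)^{\mathsf T}(\E_i\xi)/N\big|\le C\sum_a\big(\E|\Gamma_i^a|/N\big)^{1/2}.
\]
We average over $i$. The three remaining values of $i$ contribute $O(1/L)$, and we obtain the bound on $R^\xi_{12}$.

For $R^\xi_{11}$, we repeat the integration by parts under $\Q$, with $\ell=L$ and $f=(|\chi|^2-\E|\chi|^2)/N$. This gives $\E[f(|\chi|^2/N-\kappa q_L)]\to0$, and thus $\E f^2\le C\kappa+o(1)$.
\end{proof}

\section{Proof of Theorem~\ref{t.main}}\label{s.main}

By Lemma~\ref{l.cont}, we may assume that $\nu_N$ is supported in $\supp\nu$, and so that $\nu$ has full support. By Lemma~\ref{l.moments}, it suffices to study $f_N:=N^{-1}\E\log Z_N(\nu_N)$. We write $n_b:=\nu(\Sigma_b)$ and $\psi:=\sum_bn_b\psi_b$.

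\begin{proposition}[Upper bound]\label{p.upper}
We have $\limsup_{N\to\infty}f_N\le\sS_\tau(\nu)$.
\end{proposition}

\begin{proof}
Fix $p\in\cQ$ with $p(1)\preceq c_\nu$, fix $\eps>0$, and let $L$ be large. For $t\in[0,1]$ and $h\in\cQ$ constant on the intervals $[m_\ell,m_{\ell+1})$, we consider the enriched model of type (I) with the following data.
\begin{itemize}
\item $\theta=t/N$, and $H_\circ=-\frac N2h(1)\cdot c_{\nu_N}$ on $\{\rho_N=\nu_N\}$.
\item The field $w$ has path $(1-t)p$, and the rows of $z$ have covariance $(1-t)(c_\nu-p(1))$.
\item The field $v$ has path $h$, plus the perturbation with parameters $\lambda=(\lambda^X_{\ell,a})$.
\end{itemize}
Let $\lambda^\circ$ have all its coordinates equal to $2/L$. We maximize
\[
J(t,h,\lambda):=\bar F(t,h,\lambda)+\tfrac12\la h,p\ra_{L^2}-\eps t-L^2|\lambda-\lambda^\circ|^2
\]
over the compact set on which $\tr h(1)\le K(1-t)$, with $K$ as in Lemma~\ref{l.moments}. Let $(t,h,\lambda)$ be a maximizer.

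Since the perturbation changes $\bar F$ by at most $C/L$, we have $|\lambda-\lambda^\circ|\le1/(2L)$. By maximality, the second differences of $\bar F$ in Lemma~\ref{l.fluct} are then at most $2L^2\eta^2$. Proposition~\ref{p.overlap} yields $\limsup_N\cD^X\le CL^{-1/4}$ at the maximizer.

Suppose that $t>0$. Since $\sr^U\in\cQ$ and $\tr\sr^U(1)\le K$, the point $(t-\delta,h+\delta\sr^U,\lambda)$ is admissible for small $\delta>0$. By~\eqref{e.ibp}, the derivative of $\bar F$ in the direction $h'$ is $-\frac12\la h',\sr^X\ra_{L^2}$, and
\[
\partial_t\bar F=-\tfrac12\E\big\la R^U_{12}\cdot(R^X_{12}-p_{\alpha^1\wedge\alpha^2})\big\ra+O(|c_{\nu_N}-c_\nu|).
\]
Maximality therefore gives
\[
\eps\le\partial_t\bar F+\tfrac12\la\sr^U,\sr^X-p\ra_{L^2}=-\tfrac12\E\big\la R^U_{12}\cdot(R^X_{12}-\sr^X_{\alpha^1\wedge\alpha^2})\big\ra+o(1)\le CL^{-1/8}+o(1).
\]
This is impossible if $L$ is large in terms of $\eps$, and $N$ is large. Hence $t=0$. Comparing with the point $(1,0,\lambda^\circ)$ and removing the perturbation, we obtain
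\[
f_N\le\bar F(0,h,0)+\tfrac12\la h,p\ra_{L^2}+\eps+C/L.
\]
At $t=0$, the sites interact only through the constraint $\rho_N=\nu_N$. For any $\phi$, we can add $\sum_i\phi(\sigma_i)-N\int\phi\,\d\nu_N$ to the Hamiltonian without changing it, and then drop the constraint. By fact (ii),
\[
\bar F(0,h,0)\le\sum_b\nu_N(\Sigma_b)\psi_b(c_\nu,p,h,\phi)-\int\phi\,\d\nu_N.
\]
We let $N$ tend to infinity along a subsequence that achieves the upper limit and on which $h$ converges, and then optimize over $\phi$. This gives
\[
\limsup f_N\le\sup_{h\in\cQ}\big\{\Psi_\nu(c_\nu,p,h)+\tfrac12\la h,p\ra_{L^2}\big\}+\eps+C/L.
\]
It remains to let $L\to\infty$, to let $\eps\to0$, and to optimize over $p$.
\end{proof}

\begin{proposition}[Lower bound]\label{p.lower}
We have $\underline f:=\liminf_{N\to\infty}f_N\ge\sS_\tau(\nu)$.
\end{proposition}

\begin{proof}
\noindent\emph{Step 1: Relaxing the constraint.}
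Fix $\Lambda\ge1$. We use the enriched model of type (II), with species of law $(n_b)$, with $z=0$, and with $v$ and $w$ consisting of the perturbation only. We write $\mathsf F_N(\theta,\lambda):=\E V_0$.

There are polynomially many empirical measures, and $\sup_{\delta\ge0}(\sqrt\delta-\Lambda\delta^2)\le C\Lambda^{-1/3}$. If $|\theta N-1|\le C/L$, then Lemma~\ref{l.cont} and~\eqref{e.ibp} give
\begin{equation}\label{e.relax}
|\mathsf F_N(\theta,\lambda)/N-f_N|\le C\Lambda^{-1/3}+C/L+o_N(1).
\end{equation}
The same holds with $\Lambda/2$ in place of $\Lambda$. Comparing the two by Jensen's inequality, we get
\begin{equation}\label{e.close}
\Lambda\,\E\la|\rho_N-\nu|^2\ra\le C\Lambda^{-1/3}+C/L+o_N(1).
\end{equation}

\smallskip
\noindent\emph{Step 2: Choice of the parameters.}
Fix $L$. Let $\varpi$ be a smooth, compactly supported probability density for $(\gamma,\lambda)$, where $\gamma\in(1,1+1/L)$ and the coordinates of $\lambda$ lie in $(1/L,3/L)$. We set $a_N:=\int\mathsf F_N(\gamma/N,\lambda)\,\varpi$ and
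\[
\mathcal I_N(\gamma,\lambda):=\Big(\mathsf F_{N+1}-\mathsf F_N-\frac\theta N\partial_\theta\mathsf F_N\Big)\Big(\frac\gamma{N+1},\lambda\Big).
\]
We have $|\theta\partial_\theta\mathsf F_N|\le CN$ by~\eqref{e.ibp}, and $\varpi$ is smooth. A change of variables in $\gamma$ thus shows that
\[
a_{N+1}-a_N=\int\mathcal I_N\,\varpi+O(1/N).
\]
Moreover, $\liminf(a_{N+1}-a_N)\le\liminf a_N/N$, and $\mathcal I_N\ge-C_L$ by Jensen's inequality.

The second differences in Lemma~\ref{l.fluct} integrate to $O(\eta^2)$ against $\varpi$. Hence the $\varpi$-average of $\E|O-\E O|$ tends to zero for every parameter. By Markov's inequality, \eqref{e.relax} and Proposition~\ref{p.overlap}, we can find arbitrarily large $N$, and parameters $(\gamma,\lambda)$, such that the model with $N$ sites and $\theta=\gamma/(N+1)$ satisfies
\begin{equation}\label{e.selected}
\mathcal I_N\le\underline f+C\Lambda^{-1/3}+C/L,\qquad\cD^X+\cD^U+\E\la|\rho_N-\E\la\rho_N\ra|\ra\le CL^{-1/4}.
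\end{equation}
We make such a choice for each $L$, with $N\ge L$. In Steps~3 and~4, the notation $o(1)$ refers to the limit $L\to\infty$ with $\Lambda$ fixed. We set
\[
\rho:=\E\la\rho_N\ra,\qquad c:=\E\la R^X_{11}\ra=c_\rho,\qquad\bar h:=\E\la R^U_{11}\ra,\qquad p:=\sr^X,\qquad h:=\sr^U.
\]

\smallskip
\noindent\emph{Step 3: Adding one site.}
The new site brings a column and a row of $g$. They define the processes
\[
\Gamma':=\sqrt\theta\sum_{i\le N}g_{i,N+1}U_i,\qquad\Gamma'':=\sqrt\theta\sum_{j\le N}g_{N+1,j}\,x(\sigma_j).
\]
Given the disorder of the model with $N$ sites, these are independent centered Gaussian processes, with covariances $\theta NR^U_{12}$ and $\theta NR^X_{12}$. If the new site has species $b$, then adding it multiplies the partition function by $\la\sum_{\sigma\in\Sigma_b}E_\sigma\ra$ for some weights $E_\sigma$. Expanding the squares in~\eqref{e.enriched}, we see that $\log E_\sigma-\log e_\sigma(\Gamma)$ tends to zero in probability under $\E\la\cdot\ra$, where $\Gamma=(\Gamma',\Gamma'')$ and
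\begin{align*}
e_\sigma(\Gamma)&:=\exp\Big(\phi_\circ(\sigma)+x\cdot\Gamma'-\frac1{2\tau}|\Gamma''-y|^2\Big),\\
\phi_\circ(\sigma)&:=-\frac{|x|^2}{2\tau}-\Lambda|\rho-\nu|^2-2\Lambda(\rho-\nu)\cdot(\delta_\sigma-\rho).
\end{align*}
The neglected terms come from the diagonal entry of $g$, from the perturbation at the new site, from $\theta\sum_ig_{i,N+1}^2-1$, and from $\rho_N-\rho$.

Let $\widehat\Gamma$ be the pair obtained by adding, to independent cascade fields with paths $h$ and $p$, Gaussian state variables with covariances $\bar h-h(1)$ and $c-p(1)$. We claim that we can replace $E_\sigma$ by $e_\sigma(\widehat\Gamma)$. More precisely, this changes by $o(1)$ both the expected logarithm of the partition function and the expected Gibbs average of any function of two replicas that is bounded by one.

To prove this, consider two families of positive weights which, together with their logarithms, are bounded in $L^2(\E\la\cdot\ra)$. Since $\la E\ra\ge e^{\la\log E\ra}$, if the two families are close in $L^1(\E\la\cdot\ra)$, then the two quantities just described are close. By Lemma~\ref{l.moments}, these $L^2$ bounds hold for $E_\sigma$, $e_\sigma(\Gamma)$ and $e_\sigma(\widehat\Gamma)$. They remain true if each coordinate of $\Gamma$ and $\widehat\Gamma$ is smoothly truncated at height $T$. We can thus replace $E_\sigma$ by $e_\sigma(\Gamma)$, and truncate both $\Gamma$ and $\widehat\Gamma$, up to an error that vanishes as $L\to\infty$ and then $T\to\infty$. After truncation, the weights are bounded above and below and have bounded derivatives. Gaussian interpolation between $\Gamma$ and $\widehat\Gamma$ then produces an error of at most $C_{T,\Lambda}(\cD^X+\cD^U+|\theta N-1|)=o(1)$. This proves the claim.

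The truncation also shows that events of vanishing probability in the model with $N$ sites keep a vanishing probability after the new site is added.

Let $\phi:=\phi_\circ+\frac12x\cdot\bar hx$. With the weights $e_\sigma(\widehat\Gamma)$, the new site decouples by fact (ii), and it becomes the single-site model that defines $\psi_b(c,p,h,\phi)$. Hence
\[
\mathsf F_{N+1}-\mathsf F_N=\psi(c,p,h,\phi)+o(1).
\]
By~\eqref{e.ibp} and~\eqref{e.selected},
\[
\frac\theta N\partial_\theta\mathsf F_N=\frac12(\bar h-\tau^{-1}I)\cdot c-\frac12\la h,p\ra_{L^2}+o(1).
\]
Since $\int\phi\,\d\rho=\frac12(\bar h-\tau^{-1}I)\cdot c-\Lambda|\rho-\nu|^2$, we deduce from~\eqref{e.close} and~\eqref{e.selected} that
\begin{equation}\label{e.value}
\psi(c,p,h,\phi)-\int\phi\,\d\rho+\frac12\la h,p\ra_{L^2}\le\underline f+C\Lambda^{-1/3}+o(1).
\end{equation}

\smallskip
\noindent\emph{Step 4: Criticality and concavity.}
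Let $\rho'$ be the law of the spin in this single-site model, with a random species. Let $p'$ be the path with values $\E[(\E_ix)(\E_ix)^{\mathsf T}]$ in the same model. In the model with $N+1$ sites, the sites are exchangeable, and the empirical measure and overlap of the first $N$ sites are still close to $\rho$ and $p_{\alpha^1\wedge\alpha^2}$. By Step~3, this implies that
\begin{equation}\label{e.critical}
|\rho'-\rho|+|p'-p|_{L^1}=o(1).
\end{equation}

The gradient of the convex function $\psi(c,p,h,\cdot)$ at $\phi$ is $\rho'$. Hence $\phi$ achieves the infimum that defines $\Psi_{\rho'}(c,p,h)$. Let $h'\in\cQ$ and $h_t:=h+t(h'-h)$. By Corollary~\ref{c.concave} and~\eqref{e.ibp},
\[
\Psi_{\rho'}(c,p,h')-\Psi_{\rho'}(c,p,h)\le\lim_{t\downarrow0}\frac{\psi(c,p,h_t,\phi)-\psi(c,p,h,\phi)}t=-\frac12\la h'-h,p'\ra_{L^2}.
\]
The function $\phi$ and the path $h$ stay bounded as $L\to\infty$. Combining the last display with~\eqref{e.value} and~\eqref{e.critical}, we get, for every $h'\in\cQ$,
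\[
\Psi_{\rho'}(c,p,h')+\frac12\la h',p\ra_{L^2}\le\underline f+C\Lambda^{-1/3}+(1+|h'(1)|)\,o(1),
\]
where the term $o(1)$ does not depend on $h'$.

\smallskip
\noindent\emph{Step 5: Conclusion.}
We let $\Lambda$ tend to infinity, choosing $L$ large for each $\Lambda$. By~\eqref{e.close}, we obtain sequences $\rho_n\to\nu$, $c_n\to c_\nu$ and $p_n\preceq c_n$, with $\rho_n(\Sigma_b)=n_b$, such that for every $h'\in\cQ$,
\[
\limsup_{n\to\infty}\Big\{\Psi_{\rho_n}(c_n,p_n,h')+\frac12\la h',p_n\ra_{L^2}\Big\}\le\underline f.
\]
By Helly's theorem, we may assume that $p_n$ converges in $L^1$ to an increasing path $p_\infty\preceq c_\nu$. Given $\eps>0$, we choose $p\in\cQ$ with $p\preceq p_\infty$ and $|p-p_\infty|_{L^1}\le\eps$. Then $\la h',p\ra_{L^2}\le\lim\la h',p_n\ra_{L^2}$.

On the set of $\rho$ with $\rho(\Sigma_b)=n_b$ for all $b$, the function $\rho\mapsto\Psi_\rho(c_\nu,p,h')$ is finite and concave near the relative interior point $\nu$. It is therefore continuous at $\nu$. Using also~\eqref{e.lip}, we conclude that
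\[
\Psi_\nu(c_\nu,p,h')+\frac12\la h',p\ra_{L^2}\le\underline f+C\eps\qquad\text{for every }h'\in\cQ.
\]
Thus $\sS_\tau(\nu)\le\underline f+C\eps$, and $\eps$ is arbitrary.
\end{proof}

Theorem~\ref{t.main} follows from Propositions~\ref{p.upper} and~\ref{p.lower}.

\section{General Hamiltonians}\label{s.general}

We recall that $\|A\|_{\mathrm{op}}\le C$ outside of an event of probability at most $2e^{-N}$; see~\cite[Theorem~4.4.5]{Vershynin}. When this bound holds, all the measures $L_N(X)$ lie in a fixed compact set $\mathcal K$.

\begin{proof}[Proof of Theorem~\ref{t.general}]
\noindent\emph{Step 1: Reduction to Gaussian entries.}
Changing one row of $A$ moves $L_N(X)$ by at most $2/N$. By the bounded differences inequality, $F_N(\Phi)-\E F_N(\Phi)$ tends to zero almost surely.

On $\mathcal K$, we can approximate $\Phi$ uniformly by smooth functions of finitely many integrals of smooth, compactly supported test functions. For such a function, the third derivative of $NF_N(\Phi)$ in one entry of $A$ is bounded. By the Lindeberg principle~\cite{Chatterjee}, replacing $A$ by $G$ changes $\E F_N(\Phi)$ by $O(N^{-1/2})$. We may thus assume that $A=G$.

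\smallskip
\noindent\emph{Step 2: The discretized model.}
From now on, constants depend only on $k$ and on the Lipschitz constant of $\Phi$. Let $\Sigma$ be as in~\eqref{e.def.Ftau}, and set
\[
\mathcal Z:=\sum_{\boldsymbol\sigma}e^{N\Phi(\rho_N)}\prod_{i=1}^N\mu_{b_i,\tau}(x_i)\,\mathsf k\big(y_i-(GX)_i\big),\qquad\mathsf k(u):=\Big(\frac\tau{2\pi}\Big)^{k/2}e^{-|u|^2/(2\tau)}.
\]
We decompose the sum according to the value of $\rho_N$. Lemma~\ref{l.cont} allows us to restrict to a finite net of values, and Theorem~\ref{t.main} then shows that $N^{-1}\log\mathcal Z$ converges to $\cF_\tau(\Phi)$ in probability.

It remains to compare $N^{-1}\log\mathcal Z$ with $F_N(\Phi)$, on the event $\|G\|_{\mathrm{op}}\le3$. Replacing $\mu_b$ by $\mu_{b,\tau}$ changes $F_N(\Phi)$ by $O(\tau)$. For fixed $s\in\R$, a comparison of Riemann sums gives
\begin{equation}\label{e.riemann}
\sum_{y\in\tau\Z^k}\mathsf k(y-u)\,e^{s|y-u|}=1+O(\sqrt\tau),
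\end{equation}
uniformly in $u\in\R^k$. Since $N|\Phi(\rho_N)-\Phi(L_N(X))|\le C\sum_i\min(|y_i-(GX)_i|,1)$, it follows that
\[
N^{-1}\log\mathcal Z\le F_N(\Phi)+C\sqrt\tau.
\]

\smallskip
\noindent\emph{Step 3: Large pre-activations.}
The estimate~\eqref{e.riemann} remains valid with the sum restricted to $[-1/\tau,1/\tau]^k$, provided that $|u|\le1/\tau-1$. For every $X$, this condition fails for $u=(GX)_i$ at no more than $n:=\lceil C\tau^2N\rceil$ sites.

For a set $I$ of $n$ sites, let $\mathcal Z^I$ be obtained from $\mathcal Z$ by imposing $y_i=0$ and omitting the factor $\mathsf k$ at each $i\in I$. Let $\la\cdot\ra_I$ be the associated Gibbs measure. By the above,
\[
e^{NF_N(\Phi)}\le e^{CN\sqrt\tau}\sum_I\mathcal Z^I,
\]
and there are at most $e^{Cn\log(1/\tau)}$ sets $I$. By Jensen's inequality,
\[
\log\mathcal Z\ge\log\mathcal Z^I-Cn\log(1/\tau)-\frac{T_I}{2\tau},\qquad\text{where}\quad T_I:=\Big\la\sum_{i\in I}|(GX)_i|^2\Big\ra_I.
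\]
The measure $\la\cdot\ra_I$ does not depend on the rows of $G$ indexed by $I$, and $\E|(GX)_i|^2\le k$ for each fixed $X$. Another application of Jensen's inequality gives $\E e^{T_I/(4k)}\le e^{Cn}$. By a union bound, with probability tending to one, we have $T_I\le Cn\log(1/\tau)$ for all $I$. Hence
\[
F_N(\Phi)\le N^{-1}\log\mathcal Z+C\sqrt\tau.
\]

We have shown that every limit point of $\E F_N(\Phi)$ is within $C\sqrt\tau$ of $\cF_\tau(\Phi)$. As $\tau$ is arbitrarily small, the limit exists and satisfies~\eqref{e.general}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.profile}]
Let $d_N(\nu)$ be the distance from $\nu$ to the set in the statement. For $\delta>0$, let $\omega_\delta>0$ be the smallest $\mu_b$-measure of a ball of radius $\delta$ centered in $\supp\mu_b$, over all $b$. We restrict the integral in~\eqref{e.def.F} to a product of such balls around an optimal configuration. When $\|A\|_{\mathrm{op}}\le C$, this gives
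\[
-d_N(\nu)-C\delta+\beta^{-1}\log\omega_\delta\le\beta^{-1}F_N\big(-\beta\,d(\cdot,\nu)\big)\le-d_N(\nu).
\]
By Theorem~\ref{t.general}, $d_N(\nu)$ therefore converges almost surely to
\[
d_\infty(\nu):=-\lim_{\beta\to\infty}\beta^{-1}\cF\big(-\beta\,d(\cdot,\nu)\big).
\]
The functions $d_N$ are $1$-Lipschitz, so almost surely the convergence is uniform on $\mathcal K$. For large $N$, the sets in the statement are contained in $\mathcal K$. They thus converge in Hausdorff distance to $\{d_\infty=0\}$.
\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{ASS} M.~Aizenman, R.~Sims, and S.~L. Starr. Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. \emph{Phys. Rev. B}, 68, 2003.

\bibitem{BS} \'A.~Backhausz and B.~Szegedy. Action convergence of operators and graphs. \emph{Canad. J. Math.}, 74, 2022.

\bibitem{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.

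\bibitem{BM} J.~Boursier and J.-C. Mourrat. Free energy of non-convex multi-species Ising spin glasses with external fields. arXiv:2610.18350.

\bibitem{CCGM} F.~Camilli, P.~Contucci, F.~Gerace, and E.~Mingione. Free energy of single-layer neural networks: general bounds beyond convexity and an exact Gaussian-mixture formula. arXiv:2612.04281.

\bibitem{Chatterjee} S.~Chatterjee. A generalization of the Lindeberg principle. \emph{Ann. Probab.}, 34, 2006.

\bibitem{CHI} H.-B. Chen, F.-H. Ho, and V.~Issa. A formula for the free energy of non-convex vector spin glasses. arXiv:2610.18744.

\bibitem{CIM} H.-B. Chen, V.~Issa, and J.-C. Mourrat. Free energy of non-convex multi-species spin glasses with centered Ising spins. arXiv:2606.16636.

\bibitem{CMvec} H.-B. Chen and J.-C. Mourrat. On the free energy of vector spin glasses with nonconvex interactions. \emph{Probab. Math. Phys.}, 6, 2025.

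\bibitem{CMsph} H.-B. Chen and J.-C. Mourrat. Free energy of non-convex multi-species spherical spin glasses. arXiv:2609.32710.

\bibitem{CM} H.-B. Chen and J.-C. Mourrat. On Hamilton--Jacobi equations and perceptron models. arXiv:2611.20870.

\bibitem{FuSohn} Fu and Sohn. Parisi formula for Ising and spherical perceptrons. Preprint, 2026.

\bibitem{Gardner} E.~Gardner. The space of interactions in neural network models. \emph{J. Phys. A}, 21, 1988.

\bibitem{GG} S.~Ghirlanda and F.~Guerra. General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. \emph{J. Phys. A}, 31, 1998.

\bibitem{Ho} F.-H. Ho. Convergence of the free energy of vector spin glasses with non-convex interactions. arXiv:2609.39307.

\bibitem{MX} E.~Milman and B.~Xu. Standard bubbles (and other M\"obius-flat partitions) on model spaces are stable. Preprint, 2025.

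\bibitem{MZ} A.~Montanari and K.~Zhou. Overparametrized linear dimensionality reductions: from projection pursuit to two-layer neural networks. Preprint, 2022.

\bibitem{Mourrat} J.-C. Mourrat. Nonconvex interactions in mean-field spin glass models. \emph{Probab. Math. Phys.}, 2, 2021.

\bibitem{OAising} OpenAI. The free energy of the Ising random perceptron. Preprint, September 2026.

\bibitem{OAsph} OpenAI. The free energy of the spherical random perceptron. Preprint, September 2026.

\bibitem{OAmp} OpenAI. The M\'ezard--Parisi formula for diluted spin glasses. Preprint, September 2026.

\bibitem{PT} D.~Panchenko and M.~Talagrand. Guerra's interpolation using Derrida--Ruelle cascades. Preprint, 2007.

\bibitem{Talagrand} M.~Talagrand. \emph{Mean field models for spin glasses. Volume II}. Springer, 2011.

\bibitem{Vershynin} R.~Vershynin. \emph{High-dimensional probability}. Cambridge University Press, 2018.

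\end{thebibliography}

\end{document}
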